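\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}

\title{Non-planar hyperbolic H\'enon maps with connected Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct hyperbolic quadratic H\'enon maps with connected Julia set which do not come from one-dimensional dynamics. They have real coefficients, arbitrarily small Jacobian and two distinct attracting cycles. No iterate is conjugate on the Julia set to the natural extension of a hyperbolic polynomial, or of any other expanding map of a compact metric space. The proof is not computer assisted.
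\end{abstract}

\maketitle

\section{Introduction: definitions and main results}

The H\'enon family
\begin{equation}\label{henon}
f(x,y)=(x^2+c+\ep y,\ x),\qquad c\in\C,\ \ep\in\C^*,
\end{equation}
degenerates to the quadratic family $x^2+c$ at $\ep=0$. Much of our picture of its Julia sets is inherited from this limit. This paper shows that the picture is incomplete even when the map is hyperbolic, the Julia set is connected and $\ep$ is as small as we please.

\subsection{Planar maps}
Let $g$ be a hyperbolic polynomial. By the work of Hubbard and Oberste-Vorth \cite{HO} and of Forn\ae ss and Sibony \cite{FS}, the map $(g(x)+\ep y,x)$ is hyperbolic for small $\ep$. It is conjugate on its Julia set to the shift on the backward orbits of $g$ in $J(g)$. A hyperbolic H\'enon map with such a model is called \emph{planar}. The first non-planar example, a cubic map, was obtained by Ishii \cite{I1} with the help of interval arithmetic.

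\subsection{Connected Julia sets}
Bedford and Smillie \cite{BS6,BS7} developed a theory of external rays for hyperbolic H\'enon maps with connected Julia set, and showed that this set is a quotient of a solenoid. Does the theory have any non-planar example? Computer experiments suggest that it does, and Oliva \cite{O} conjectured this for a specific quadratic map; see \cite{M} and the survey \cite{I2}. To our knowledge no example has been established, in any degree. We do not treat Oliva's parameter, but we settle the existence question in the quadratic family. Put
\begin{equation}\label{star}
e_*=\frac{7\pi^2}{128\sqrt2}=0.381\ldots,\qquad
\gamma_*=\frac{75\pi^2}{256}-\frac{e_*}{8}=2.843\ldots
\end{equation}

\begin{thm}[Lemma \ref{sinks} and Theorems \ref{hyp}, \ref{conn}]\label{A}
For every large integer $k$ there are real parameters
\[
c=-2+(\gamma_*+o(1))4^{-k},\qquad \ep=(e_*+o(1))4^{-k}
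\]
such that $f$ is hyperbolic, its Julia set is connected, and it has attracting cycles of periods $k+1$ and $k+3$.
\end{thm}

\subsection{Natural extensions}
A quadratic polynomial has at most one attracting cycle in $\C$, so these maps behave like no polynomial of the same degree. Counting cycles does not rule out a model of higher degree for an iterate of $f$. We use a different obstruction, which rules out all expanding models at once.

By an \emph{expanding map} we mean a continuous open surjection $g$ of a compact metric space $M$ which is positively expansive: for some $r>0$, the forward orbits of any two distinct points become $r$-separated. A hyperbolic rational map on its Julia set is an example. The \emph{natural extension} of $g$ is the homeomorphism induced by $g$ on the space of its backward orbits.

\begin{thm}[Theorem \ref{nonplanar}]\label{Bthm}
For the maps of Theorem \ref{A}, no iterate $f^N$, $N\ge1$, is topologically conjugate on the Julia set to the natural extension of an expanding map. In particular $f$ and all its iterates are non-planar.
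\end{thm}

Hyperbolic H\'enon maps are structurally stable \cite{BJ} and have finitely many attracting cycles \cite{BS1}. Hence:

\begin{cor}
The family \eqref{henon} has infinitely many hyperbolic components consisting of non-planar maps with connected Julia set.
\end{cor}

\subsection{Four critical values}
We work with whole orbits $(x_n)$. For small $\ep$ the critical value of $x^2+c$ splits according to the past of the orbit: into two values at scale $\ep$, into four at scale $\ep^2$, and so on. Berger \cite{B} used the first splitting, near $(c,\ep)=(-2,0)$, to obtain two coexisting renormalizations in the real H\'enon family. We borrow this configuration, together with the classical rescaling of returns near a homoclinic tangency \cite{PT}.

Connectedness requires control of \emph{every} complex past. The difficulty is that the second splitting has the same order as the renormalization windows. For the periods $k+1$ and $k+3$ we compute it, and find that all four values fall in the two basins. The first splitting also makes the stable holonomy unbounded, and this gives Theorem \ref{Bthm}.

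\subsection{Notation and terminology}
For $z\in\C^2$ we write $f^n(z)=(x_n,x_{n-1})$, so that
\[
x_{n+1}=x_n^2+c+\ep x_{n-1}.
\]
The orbit of a second point $z'$ is $(x'_n)$, and $\delta_n=x_n-x_n'$. Consider the linear equation
\begin{equation}\label{lin}
v_{n+1}=a_nv_n+\ep v_{n-1}.
\end{equation}
Tangent vectors $(v_n,v_{n-1})$ along an orbit satisfy it with $a_n=2x_n$. The differences $\delta_n$ satisfy it with $a_n=x_n+x_n'$.

The sets $K^+$ and $K^-$ consist of the points with bounded forward and backward orbit. We put $K=K^+\cap K^-$ and $J^\pm=\partial K^\pm$. The \emph{Julia set} is $J=J^+\cap J^-$, and $f$ is \emph{hyperbolic} if $J$ is a hyperbolic set. The Green function $G^+=\lim 2^{-n}\log^+\|f^n\|$ is plurisubharmonic and vanishes exactly on $K^+$. For $|\ep|<1$ we have $J^-=K^-$. For $(c,\ep)$ near $(-2,0)$ the usual filtration gives
\begin{equation}\label{filt}
|x_{n-1}|\le\max(3,|x_n|)\ \text{ on }K^-,\qquad |x_n|\le3\ \text{ on }K.
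\end{equation}

Throughout, $k$ is a large integer, $h=4^{-k}$, and $\sigma$ is a sign. The symbols $O$ and $o$ refer to $k\to\infty$, and are uniform in the parameters, points and times under consideration.

\section{Return maps and the critical line}

\subsection{Return maps}
Define
\begin{gather*}
n_+=k+1,\quad n_-=k+3,\qquad A_+=-\frac2\pi,\quad A_-=\frac{32}{3\pi},\\
X_\sigma=\frac{e_*(1-\sigma\sqrt2)}8,\qquad Y_\sigma=\sqrt{2+\sigma\sqrt2},\qquad
\kappa_\sigma=\frac{A_\sigma^2e_*^2}{2\sqrt2}.
\end{gather*}
Then $|A_\sigma|<3.4$ and $\kappa_\sigma<0.6$. The numbers $\ell_\sigma=2\kappa_\sigma Y_\sigma$ are
\begin{equation}\label{ell}
\ell_+=\frac{49\pi^2}{8192}\sqrt{1+\tfrac1{\sqrt2}}<0.08,\qquad
\ell_-=\frac{49\pi^2}{288}\sqrt{1-\tfrac1{\sqrt2}}<0.91.
\end{equation}

For $(Z,Y)$ in a bounded subset of $\C^2$, let $\chi_\sigma(Z,Y)$ be the point with
\[
x_0=h\,(X_\sigma+Z/A_\sigma),\qquad x_{-1}=\sigma\sqrt{x_0-c-\ep Y}.
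\]
Thus $Y=x_{-2}$, and $\chi_\sigma$ is a holomorphic chart near $(0,\sigma\sqrt2)$. Let $\Psi(t)=2\cos\sqrt t$, an entire function. Let $\beta$ be the solution near $2$ of $\beta^2+c+\ep\beta=\beta$.

\begin{mthm}[Two return maps]\label{main}
For large $k$ there is a nonempty open set $U_k\subset\R^2$ of parameters $(c,\ep)$ with the following properties.
\begin{itemize}
\item[$(a)$] $c=-2+(\gamma_*+o(1))h$ and $\ep=(e_*+o(1))h$.
\item[$(b)$] For $(Z,Y)$ in any fixed bounded set,
\[
f^{n_\sigma}\chi_\sigma(Z,Y)=\chi_\sigma\bigl(Z^2-\sigma\kappa_\sigma(Y-Y_\sigma)+o(1),\ Y_\sigma+o(1)\bigr),
\]
and the orbit of $\chi_\sigma(Z,Y)$ has $|x_n|>1/2$ for $0<n<n_\sigma$.
\item[$(c)$] If $x_0=O(\sqrt h)$ and $x_{-1}=\sqrt2+o(1)$, then
$x_{k+1}=\Psi(\pi^2/4+x_0^2/h)+o(1)$.
\item[$(d)$] The real square $[-\beta,\beta]^2$ is mapped into itself.
\end{itemize}
\end{mthm}

\begin{proof} See \S\ref{proof}. \end{proof}

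Until the end of \S\ref{holonomy} we assume $(c,\ep)\in U_k$. In particular $0<\ep<h/2$.

\begin{lem}[Attracting cycles]\label{sinks}
The map $f$ has an attracting cycle of period $n_\sigma$ whose basin contains $\chi_\sigma(Z,Y)$ whenever $|Z|\le0.95$ and $|Y-Y_\sigma|\le0.01$.
\end{lem}

\begin{proof}
Since $0.95^2+0.006<0.95$, the return map in Theorem \ref{main}$(b)$ sends this closed bidisk into its interior. By the Schwarz Lemma it has an attracting fixed point which attracts the whole bidisk. The period is exactly $n_\sigma$ by the last assertion of $(b)$.
\end{proof}

\subsection{The critical line}
Let $\B$ be the union of the two basins, so that $J\subset K^-\setminus\B$. For any orbit put
\[
L_n=x_n-\frac\ep8(1-x_{n-1}).
\]
The line $L_0=0$ will play the role of the critical point.

\begin{lem}\label{crit}
Let $z\in K^-$ satisfy $L_0=O(h)$. Then $x_{-1}=\sigma\sqrt2+O(h)$ for some $\sigma$, and $f^{n_\sigma}(z)=\chi_\sigma(\hat Z,Y_\sigma+o(1))$, where
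\begin{equation}\label{Zhat}
\hat Z=(A_\sigma L_0/h)^2+\omega+o(1),\qquad\omega\in\{0,\sigma\ell_\sigma\}.
\end{equation}
Consequently
\begin{equation}\label{gap}
|L_n|\ge h/50\quad\text{on }K^-\setminus\B,\ \text{for all }n.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{filt}, $x_0=O(h)$ and $|x_n|\le3$ for $n<0$. Solving the recurrence backwards twice gives $x_{-1}=\sigma\sqrt2+O(h)$ and $x_{-2}=\pm Y_\sigma+O(h)$. Hence $z=\chi_\sigma(Z,x_{-2})$ with $Z=A_\sigma L_0/h+o(1)$, and \eqref{Zhat} follows from Theorem \ref{main}$(b)$.

If $|L_0|<h/50$, then $|\hat Z|<0.92$ by \eqref{ell}, so $z\in\B$. As $K^-\setminus\B$ is invariant, this proves \eqref{gap}.
\end{proof}

\subsection{Cones}
Given a sequence $(a_n)$, we call a time $m$ \emph{singular} if $|a_m|<1/5$, and \emph{regular} otherwise. A singular time $m$ is \emph{admissible} if $|a_{m-1}|,|a_{m+1}|,|a_{m+2}|\ge2$ and
\[
b_m:=a_m+\frac{\ep}{a_{m-1}}+\frac{\ep}{a_{m+1}}\quad\text{satisfies}\quad|b_m|\ge\frac h{100}.
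\]
For regular $n$, let $n^*=n+1$ if $n+1$ is regular, and $n^*=n+3$ otherwise.

\begin{lem}[Cones]\label{cone}
Let $n$ be regular, and suppose $n+1$ is regular or admissible. If $v$ solves \eqref{lin} and $100h|v_{n-1}|\le|v_n|$, then
\[
|v_{n^*-1}|\le15|v_{n^*}|,\qquad |v_{n^*}|\ge h^{(n^*-n)/2}|v_n|.
\]
\end{lem}

\begin{proof}
We may assume $v_n\neq0$. Then $v_{n+1}=(a_n+\theta)v_n$ with $|\theta|\le1/200$, which settles the case $n^*=n+1$.

Suppose $m=n+1$ is singular. Then $v_{m-1}/v_m=1/a_{m-1}+\theta'$ with $|\theta'|\le1/500$. Put $b=b_m+\ep\theta'$, so that $|b|\ge9h/1000$. We have
\[
\frac{v_{m+1}}{v_m}=b-\frac\ep{a_{m+1}},\qquad \frac{v_{m+2}}{v_m}=a_{m+1}b.
\]
Hence $|v_{m+1}/v_{m+2}|\le\frac12\bigl(1+\frac{250}9\bigr)<15$ and $|v_{m+2}|\ge h|v_n|/100$.
\end{proof}

If all later singular times are admissible, the lemma can be iterated along $n,n^*,n^{**},\dots$ This sequence contains every time $j>n$ such that both $j-1$ and $j$ are regular.

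We say that a pair $(z,z')$ is \emph{acute at time $n$} if $\re(L_n\overline{L_n'})\ge0$. A pair $(z,z)$ is acute at all times.

\begin{lem}\label{adm}
Suppose that either $z=z'\in K^-\setminus\B$ or $z,z'\in J$, and let $a_n=x_n+x_n'$. If $m$ is singular and the pair is acute at times $m-1$ and $m$, then $m$ is admissible.
\end{lem}

\begin{proof}
Let $\mu=\max(|L_m|,|L_m'|)$. By acuteness and \eqref{gap},
\[
|L_m+L_m'|\ge\mu\ge h/50.
\]
By \eqref{filt}, $L_m=x_m+O(h)$ and $L_m'=x_m'+O(h)$. So $|x_m|,|x_m'|\le1/5+O(h)$. It follows that $x_{m-1},x_{m+1},x_{m+2}$ are within $0.2$ of $\sigma\sqrt2,-2,2$ respectively, and within $O(\mu)$ of these values. The same holds for $z'$, with the same $\sigma$ because the pair is acute at time $m-1$. Thus $|a_{m-1}|,|a_{m+1}|,|a_{m+2}|\ge2$ and
\[
b_m=a_m+\ep\Bigl(\frac{\sigma}{2\sqrt2}-\frac14\Bigr)+O(h\mu)=L_m+L_m'+O(h\mu).
\]
Therefore $|b_m|\ge\mu/2\ge h/100$.
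\end{proof}

\section{Applications of Theorem \ref{main}}

By Lemma \ref{adm}, the Cone Lemma applies to tangent vectors along every orbit in $K^-\setminus\B$, including those which escape. We combine it with three known results.

\begin{itemize}
\item[(BG)] A diffeomorphism has a dominated splitting over a compact invariant set if the corresponding ratio of singular values of $Df^n$ decays exponentially in $n$, uniformly on that set \cite[Theorem A]{BG}.
\item[(LP)] Suppose that a quadratic H\'enon map has Jacobian of modulus less than $1/4$, has a dominated splitting over $J$, and has no cycle with a root of unity as a multiplier. Then it is hyperbolic \cite{LP}.
\item[(BS)] A dissipative H\'enon map has connected Julia set if and only if, for almost every $z$ with respect to the measure of maximal entropy, $G^+$ has no critical point on $W^u(z)\setminus K^+$ \cite[Theorems 0.2 and 7.3]{BS6}.
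\end{itemize}

\begin{thm}[Hyperbolicity]\label{hyp}
For Lebesgue almost every parameter in $U_k$ the map $f$ is hyperbolic. Its unstable vectors over $J$ satisfy $|v_{n-1}|\le15|v_n|$ whenever $|x_{n-1}|,|x_n|\ge1/10$.
\end{thm}

\begin{proof}
Describe a tangent direction at time $n$ by its slope $s=v_{n-1}/v_n$. Along an orbit in $J$, one of any two consecutive times is regular. From a regular time $n$ to $n^*\le n+3$, the derivative maps the disk $\{|s|\le1/(100h)\}$ into $\{|s|\le15\}$. So it contracts the hyperbolic metric of the larger disk by a uniform factor.

Hence the projective action of $Df^n$ has exponentially small spherical derivative at some direction, uniformly on $J$. That derivative is everywhere at least the ratio of the smaller to the larger singular value. By (BG) there is a dominated splitting over $J$. The dominating direction is a limit of images of directions taken in the larger disk far in the past, so it satisfies the stated bound.

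Fix a period and a root of unity. The complex parameters having a cycle with this period and multiplier form a constructible set. It misses the open horseshoe region, where all cycles are saddles, so it lies in an algebraic curve. The countable union of these curves meets $\R^2$ in a null set. Off this set (LP) applies, and the dominating direction is the unstable one.
\end{proof}

From now on we fix a parameter as in Theorem \ref{hyp}.

\begin{thm}[Connectedness]\label{conn}
The Julia set of $f$ is connected.
\end{thm}

\begin{proof}
Let $z\in J$ and $w\in W^u(z)\setminus K^+$, and let $v\ne0$ be tangent to $W^u(z)$ at $w$. Note that $w\in K^-\setminus\B$.

A coordinate of modulus less than $1/5$ in the orbit of $z$ is followed by two of modulus greater than $1$. So there are arbitrarily negative $n$ with $|x_{n-1}(z)|,|x_n(z)|\ge1/5$. If such an $n$ is negative enough, it is regular for $w$, and $|v_{n-1}|\le16|v_n|$ by Theorem \ref{hyp} and the continuity of the tangent directions of $W^u_{\rm loc}$.

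By Lemma \ref{cone}, for all large $n$ we have $v_n\ne0$ and $|v_{n-1}|\le15|v_n|$. Along the orbit of $w$ we then have
\[
\frac{v_{n+1}}{x_{n+1}}=\frac{2v_n}{x_n}\bigl(1+O(|x_n|^{-1})\bigr),
\]
and $\sum|x_n|^{-1}$ converges. So $2^{-n}v_n/x_n$ has a nonzero limit. Near $w$ the pluriharmonic functions $2^{-n}\log|x_n|$ converge uniformly to $G^+$, and therefore this limit is $2\,\partial G^+(v)$. Thus $w$ is not a critical point of $G^+$ on $W^u(z)$, and (BS) applies.
\end{proof}

\section{A detailed analysis of the stable holonomy}\label{holonomy}

In a natural extension, two points of one fibre can be moved together as far as we like without leaving a common fibre. We shall move a pair of asymptotic points of $J$ across the critical line. One point crosses while the other turns back, so the two orbits come together one step later than before. Repeating the move will contradict the uniform contraction of fibres.

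\subsection{Asymptotic pairs}

\begin{lem}\label{pairs}
Let $z,z'\in J$ satisfy $\delta_n\to0$ as $n\to+\infty$, and $|x_1|\ge1/2$. Suppose that the pair is acute at all times $n\ge1$. Then
\[
|\delta_1|\le100h|\delta_0|,\qquad\text{and}\qquad\re(L_n\overline{L_n'})>0\ \text{ for all }n\ge1.
\]
\end{lem}

\begin{proof}
Let $a_n=x_n+x_n'$. By acuteness the time $1$ is regular, and by Lemma \ref{adm} all later singular times are admissible.

The point $z'$ lies on the stable manifold of $z$. Since $|\det Df|=\ep$ and the unstable direction is expanded, $\limsup|\delta_n|^{1/n}\le\ep$. If we had $|\delta_n|>100h|\delta_{n-1}|$ at a regular time $n\geq1$, iterating Lemma \ref{cone} would give $\limsup|\delta_n|^{1/n}\ge\sqrt h>\ep$. Hence
\[
|\delta_n|\le100h|\delta_{n-1}|\quad\text{at every regular }n\ge1.
\]
A singular time $m\geq2$ follows a regular one, so $\delta_m=a_{m-1}\delta_{m-1}+\ep\delta_{m-2}=O(h|\delta_{m-2}|)$. As all $|\delta_n|\le6$, we obtain
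\begin{equation}\label{small}
\delta_n=O(h)\ \ (n\ge1),\qquad\delta_n=O(h^2)\ \ (n\ge3).
\end{equation}

Now suppose $\re(L_n\overline{L_n'})=0$ for some $n\ge1$. Then
\[
|L_n|^2+|L_n'|^2=|L_n-L_n'|^2=O(h^2).
\]
Thus $n\ge2$, and Lemma \ref{crit} applies to $f^n(z)$ and $f^n(z')$. The sign $\sigma$ is the same for both, because $\delta_{n-1}=O(h)$. With $\zeta=A_\sigma L_n/h$ and $\zeta'=A_\sigma L_n'/h$ we get
\[
\hat Z=\zeta^2+\omega+o(1),\qquad\hat Z'=\zeta'^2+\omega'+o(1),\qquad
\hat Z-\hat Z'=A_\sigma\delta_{n+n_\sigma}/h=O(h),
\]
the last by \eqref{small}. The ratio $\zeta/\zeta'$ is purely imaginary, so $t\zeta^2+(1-t)\zeta'^2=0$ for some $t\in[0,1]$. Hence $\hat Z=t\omega+(1-t)\omega'+o(1)$ has modulus less than $0.92$. By Lemma \ref{sinks}, $z\in\B$, a contradiction.
\end{proof}

\subsection{Paths in $K$}
Let $G_0(2\cos\theta)=|\operatorname{Im}\theta|$ be the Green function of $[-2,2]$. It is $\frac12$-H\"older and $G_0(x^2-2)=2G_0(x)$. On $K$ we have $x_1=x_0^2-2+O(h)$, so $2G_0(x_0)\le G_0(x_1)+O(\sqrt h)$. Taking the supremum over $K$ gives
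\begin{equation}\label{thin}
\operatorname{dist}(x_0,[-2,2])=O(\sqrt h)\quad\text{on }K.
\end{equation}
In particular $\re x_1=(\re x_0)^2-2+o(1)$ on $K$.

Let $\alpha=(\alpha_0,\alpha_0)$ be the saddle fixed point with $\alpha_0=-1+O(h)$, and let $I_0=[-1.1,-0.9]$.

\begin{lem}\label{cross}
Consider a path in $K$.
\begin{itemize}
\item[$(a)$] If the range of $\re x_0$ on the path contains $I_0$, then the path contains a point of $W^s(\alpha)$ with $x_n=-1+O(h)$ for all $n\ge0$.
\item[$(b)$] Fix $r>0$. If $k$ is large and the range of $x_0$ on the path has diameter at least $r$, then the path meets $W^s(\alpha)$.
\end{itemize}
\end{lem}

\begin{proof}
$(a)$ The map $x^2-2$ sends $I_0$ onto $[-1.19,-0.79]$, which contains $I_0$ in its interior. So there are nested subpaths, on the $n$th of which $\re x_n$ has range exactly $I_0$. A common point has $\re x_n\in I_0$ for all $n\ge0$. Put $s_n=\sup_{j\ge n}|x_j-\alpha_0|$. By \eqref{lin}, $1.8s_n\le s_n+\ep s_{n-1}$ for $n\ge0$, whence $s_n\le2\ep s_{n-1}$.

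$(b)$ For some $m$ depending only on $r$, the $m$th iterate of $x^2-2$ maps every subinterval of $[-2,2]$ of length $r/3$ onto $[-2,2]$. By \eqref{thin} the range of $\re x_m$ on the path contains $I_0$. Apply $(a)$ to the image of the path under $f^m$.
\end{proof}

\subsection{A chain in the Julia set}
Let $\Omega=\{|x-1|<5/2\}$. The principal branch of $\sqrt{x+2}$ maps $\overline\Omega$ into $\Omega$, with derivative less than $3/4$ in modulus. By the contraction principle, for each $x_0\in\Omega$ the system
\[
x_{n-1}=\sqrt{x_n-c-\ep x_{n-2}},\qquad n\le0,
\]
has a unique solution in $\overline\Omega$. It is holomorphic in $x_0$, and real when $x_0$ is real. The points $(x_0,x_{-1})$ form a disk $\Delta$ with
\[
f^{-1}(\Delta)\subset\Delta\subset K^-,\qquad x_{-1}=\sqrt{x_0+2}+O(h),\qquad|dx_{-1}/dx_0|\le1.
\]

By Theorem \ref{main}$(d)$, the real points of $\Delta$ with $|x_0|\le1.1$ lie in $K$. Lemma \ref{cross}$(a)$ gives a real point $p\in\Delta\cap W^s(\alpha)$ with $x_n(p)=-1+O(h)$ for $n\ge0$. The point $q=f^{-1}(p)\in\Delta$ has $x_0(q)=1+O(h)$. Define the compact set
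\[
\Gamma=\{z\in J\cap\Delta:\ |x_0|\le1.1,\ \re(x_0^2)\ge-\ep\}.
\]

\begin{lem}\label{chain}
For every $\tau>0$, the points $p$ and $q$ are joined by a finite chain in $\Gamma$ with steps smaller than $\tau$.
\end{lem}

\begin{proof}
Let $O$ be the interior of $K^+\cap\Delta$ relative to $\Delta$. The other points of $K^+\cap\Delta$ lie in $J^+\cap K^-=J$.

We first show that $O$ does not meet $W^s(\alpha)$. Since $O\subset K$, Cauchy's estimates bound the forward orbit of any vector tangent to $O$. On the other hand, take a nonzero vector tangent to $\Delta$ at a point of $W^s(\alpha)$. The time $-1$ is regular and $|v_{-2}|\le|v_{-1}|$. By Lemma \ref{cone}, $v_n\neq0$ and $|v_{n-1}|\le15|v_n|$ for large $n$. As $a_n\to2\alpha_0$, the vector grows exponentially.

Let $I\subset K$ be the real arc of $\Delta$ from $p$ to $q$, and let $V$ be a component of $O$ which meets $I$. By Lemma \ref{cross}$(b)$ we may assume that $x_0(V)$ has diameter less than $0.05$. Thus $V$ is relatively compact in $\Delta$, and $|x_0|\le1.1$ on $\overline V$. By the maximum principle for $G^+$, the domain $V$ is simply connected. So $\partial V$ is a connected subset of $J$.

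We claim that $\re(x_0^2)\ge-\ep$ on $V$. Otherwise, as $V$ contains a real point, it contains a path on which $\re(x_0^2)$ has range exactly $[-\ep,0]$. On this path $|\re x_0|\le|\operatorname{Im}x_0|$, so $x_0=O(\sqrt h)$ by \eqref{thin}. Theorem \ref{main}$(c)$ gives
\[
x_{k+1}=\Psi(\pi^2/4+x_0^2/h)+o(1).
\]
The values of $x_0^2/h$ form a continuum of diameter at least $e_*/2$ in a fixed closed disk. Such continua form a compact family, and $\Psi$ is constant on none of them. Hence the range of $x_{k+1}$ has diameter bounded below independently of $k$. Applying Lemma \ref{cross}$(b)$ to the image of the path under $f^{k+1}$, we find a point of $W^s(\alpha)$ in $V$. This contradiction proves the claim.

Thus $\partial V\subset\Gamma$ for every such $V$. Also $p,q\in I\setminus O\subset\Gamma$. Follow $I\setminus O$ from $p$ to $q$. There are finitely many gaps of diameter at least $\tau/2$, and the two ends of each lie on one connected set $\partial V$. Bridge each of these gaps by a chain in $\partial V$.
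\end{proof}

\subsection{Fibres of a natural extension}

\begin{thm}[Non-planarity]\label{nonplanar}
No iterate of $f|_J$ is topologically conjugate to the natural extension of an expanding map.
\end{thm}

\begin{proof}
Suppose that $f^N|_J$ is conjugate to the natural extension of $g:M\to M$. Let $P:J\to M$ correspond to the projection of a backward orbit to its initial point, so that $P\circ f^N=g\circ P$. The map $P$ is open, because $g$ is an open surjection. For $j\in\mathbb Z$ consider the compact set
\[
R_j=\{(z,z')\in J\times J:\ P(f^{-j}z)=P(f^{-j}z')\}.
\]
Then $f\times f$ maps $R_j$ onto $R_{j+1}$, and the following hold.
\begin{itemize}
\item[(i)] $\sup_{R_j}|\delta_n|\to0$ as $n+j\to+\infty$. Indeed, a natural extension contracts the fibres of its projection uniformly.
\item[(ii)] Every pair in $J\times J$ with $\delta_n\to0$ as $n\to+\infty$ belongs to some $R_j$. Indeed, asymptotic orbits of a positively expansive map eventually coincide.
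\item[(iii)] Given $j$ and $\tau'>0$, there is $\tau>0$ with the following property. If $(z,z')\in R_j$, $w\in J$ and $|w-z|<\tau$, then $(w,w')\in R_j$ for some $w'$ with $|w'-z'|<\tau'$. Indeed, the fibres of an open continuous surjection of compact metric spaces vary continuously in the Hausdorff metric.
\end{itemize}

Let $Q_j=R_j\cap(\Gamma\times J)$. Let $S_j\subset Q_j$ consist of the pairs which are acute at all times $n\ge1$ and satisfy
\[
\re x'_{-1}<0,\qquad\re x_0'<0.
\]

\emph{Step 1: $S_j$ is open and closed in $Q_j$.} Let $Q_j'$ be the closed set of pairs in $Q_j$ which are acute at all times $n\ge1$. By (i) and \eqref{gap}, there is $n_1$ such that all pairs in $R_j$ are acute at all times $n\ge n_1$. On $\Gamma$ we have $|x_1|\ge1/2$. So by Lemma \ref{pairs} the finitely many remaining inequalities are strict on $Q_j'$. Hence $Q_j'$ is also open in $Q_j$.

On $Q_j'$ we have
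\begin{equation}\label{key}
x_0'^2=x_0^2+\ep(x_{-1}-x'_{-1})-\delta_1,\qquad|\delta_1|\le100h|\delta_0|.
\end{equation}
Thus $|x_0'|\le1.1+O(h)$. So $x_{-1}'^2=x_0'+2+O(h)$ has positive real part, and $\re x'_{-1}\ne0$.

It remains to exclude a pair in $Q_j'$ with $\re x'_{-1}<0$ and $\re x_0'=0$. For such a pair $x_0'=O(\sqrt h)$ by \eqref{thin}. Then \eqref{key} gives $x_0=O(\sqrt h)$ and $\delta_1=O(h^{3/2})$. Moreover $x_{-1}-x'_{-1}=2\sqrt2+o(1)$. Taking real parts in \eqref{key} and using $z\in\Gamma$, we get
\[
0\ge x_0'^2\ge-\ep+(2\sqrt2+o(1))\ep>0,
\]
which is absurd.

\emph{Step 2: if $(p,p')\in S_j$, then $(p,p'')\in S_{j+1}$ for some $p''$.} By Step 1, the set $S_j$ is at positive distance from $Q_j\setminus S_j$. Take a fine enough chain from $p$ to $q$ in $\Gamma$ (Lemma \ref{chain}) and lift it step by step using (iii), starting from $(p,p')$. The lifted chain stays in $S_j$ and ends at a pair $(q,q')$. Put $p''=f(q')$.

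Then $(p,p'')\in Q_{j+1}$, and this pair is acute at all times $n\ge1$. We have $\re x_{-1}(p'')=\re x_0(q')<0$. By \eqref{key}, $x_0(p'')=x_1(q)+O(h)=-1+O(h)$. So $(p,p'')\in S_{j+1}$.

\emph{Step 3.} By (ii), the pair $(p,\alpha)$ belongs to some $R_j$, and then clearly to $S_j$. By Step 2, for all large $j$ there is a pair $(p,p')\in S_j$. It satisfies
\[
|\delta_{-1}|\ge\re x_{-1}(p)\ge1/2,
\]
and this contradicts (i).
\end{proof}

\section{Proof of Main Theorem \ref{main}}\label{proof}

Write $c=-2+\gamma h$ and $\ep=eh$. For now $e$ and $\gamma$ range over bounded subsets of $\C$. We have
\begin{equation}\label{beta}
\beta=2-\tfrac13(\gamma+2e)h+O(h^2).
\end{equation}

\subsection{The passage near the fixed point}

\begin{lem}\label{pass}
Consider the orbit with $x_0=\eta$ and $x_1=-2+\xi h$, and put
\[
T=\xi-\frac{e\eta}4-\frac{4\gamma-e}{12}.
\]
For each fixed integer $j$, we have $x_{k+1+j}\to\Psi(4^jT)$ as $k\to\infty$. The convergence is uniform for bounded $(\xi,\eta,e,\gamma)$, together with all derivatives in these variables. Given a bounded set, there is a fixed $l$ such that $|x_n-2|<1$ for $2\le n\le k+1-l$.
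\end{lem}

\begin{proof}
The numbers $w_n=x_n-\beta$ satisfy $w_{n+1}=2\beta w_n+w_n^2+\ep w_{n-1}$. From \eqref{beta} we find $w_1=-4+O(h)$ and
\[
w_2=\Bigl(-4\xi+e\eta+\frac{4\gamma+2e}3\Bigr)h+O(h^2),\qquad
w_3=4w_2-4eh+O(h^2)=-16Th+O(h^2).
\]

We have $\Psi(t)=2-t+O(t^2)$ and $\Psi(4t)=\Psi(t)^2-2$. For $n\ge2$, while $w_n$ is small, write $w_n=\Psi(t_n)-2$ with $t_n$ small. There is an absolute $r\in(0,1/2)$ such that
\[
|t_{n+1}-4t_n|=O(h)\,(|t_n|+|t_{n-1}|)\quad\text{as long as }|t_{n-1}|,|t_n|\le r.
\]
Put $u_n=t_n/(4^{n-1}h)$. Then $u_2=O(1)$, $u_3=T+O(h)$, and
\[
|u_{n+1}-u_n|=O(h)\,(|u_n|+|u_{n-1}|).
\]
Fix $l$ with $4^{-l}(|T|+1)\le r$ on the given bounded set. By induction, $u_n=T+O(kh)$ and $|t_n|\le r$ for $3\le n\le k+1-l$. Hence $x_{k+1-l}\to\Psi(4^{-l}T)$.

We may take $l\ge-j$. In the remaining $l+j$ steps $x_{n+1}=x_n^2-2+O(h)$, which gives the limit. All the functions involved are holomorphic, so their derivatives converge too.
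\end{proof}

\subsection{The choice of parameters}
For bounded $(X,Y)$, start from the point with $x_0=hX$ and $x_{-1}=\sigma\sqrt{hX-c-\ep Y}$. In the notation of Lemma \ref{pass} it has $\eta=hX$ and
\begin{equation}\label{xi}
\xi=\gamma+\sigma e\sqrt{2-\gamma h}+h\Bigl(X^2+\frac{\sigma e(X-eY)}{2\sqrt2}\Bigr)+O(h^2).
\end{equation}
So $T=T_\sigma+O(h)$, where
\[
T_\sigma=\frac23\gamma+\frac e{12}+\sigma\sqrt2\,e.
\]
Let $F_\sigma(X,Y)$ be the coordinate $x_{n_\sigma}$ of this orbit. By Lemma \ref{pass}, the holomorphic maps
\[
\Theta_k(e,\gamma)=\bigl(F_+(X_+,Y_+)-hX_+,\ F_-(X_-,Y_-)-hX_-\bigr)
\]
converge locally uniformly to $(\Psi(T_+),\Psi(16T_-))$.

At $(e_*,\gamma_*)$ we have $T_+=\pi^2/4$ and $T_-=9\pi^2/64$. There
\[
\Psi(T_+)=\Psi(16T_-)=0,\qquad\Psi'(T_+)=A_+,\qquad16\Psi'(16T_-)=A_-.
\]
Since $(T_+,T_-)$ are linear coordinates on the $(e,\gamma)$-plane, this zero of the limit map is nondegenerate. Hence $\Theta_k$ has a unique zero nearby, which tends to $(e_*,\gamma_*)$. This zero is real, because $\Theta_k$ commutes with complex conjugation.

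Let $U_k$ correspond to the real $(e,\gamma)$ within $1/k$ of this zero at which $|\Theta_k|<h^2$. Then $(a)$ holds.

\subsection{The proof of $(b)$}
By \eqref{xi}, changing $(X,Y)$ moves $(\xi,\eta)$ by $O(h)$. By Lemma \ref{pass}, the derivatives of $x_{n_\sigma}$ with respect to $\xi$ and $\eta$ at these points tend to $A_\sigma$ and $-A_\sigma e_*/4$. Its second derivatives are bounded. Therefore
\[
\frac{F_\sigma(X,Y)-F_\sigma(X_\sigma,Y_\sigma)}h
=A_\sigma\bigl(D(X,Y)-D(X_\sigma,Y_\sigma)\bigr)+o(1),
\]
where
\[
D(X,Y)=X^2+\frac{\sigma e_*(X-e_*Y)}{2\sqrt2}-\frac{e_*X}4
=(X-X_\sigma)^2-X_\sigma^2-\frac{\sigma e_*^2}{2\sqrt2}\,Y.
\]
Also $F_\sigma(X_\sigma,Y_\sigma)=hX_\sigma+O(h^2)$, by the choice of $U_k$. With $Z=A_\sigma(X-X_\sigma)$ this gives
\[
A_\sigma\bigl(x_{n_\sigma}/h-X_\sigma\bigr)=Z^2-\sigma\kappa_\sigma(Y-Y_\sigma)+o(1).
\]

By Lemma \ref{pass}, the coordinates preceding $x_{n_\sigma}$, read backwards, tend to
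\[
2\cos\tfrac\pi4,\ 2\cos\tfrac\pi8,\ \dots\quad(\sigma=+),\qquad\quad
2\cos\tfrac{3\pi}4,\ 2\cos\tfrac{3\pi}8,\ \dots\quad(\sigma=-).
\]
Thus $x_{n_\sigma-1}\to\sigma\sqrt2$ and $x_{n_\sigma-2}\to Y_\sigma$, which proves the formula in $(b)$. All the listed limits exceed $3/4$ in modulus. Since $x_1\to-2$, the last assertion of Lemma \ref{pass} gives $|x_n|>1/2$ for $0<n<n_\sigma$.

\subsection{The proofs of $(c)$ and $(d)$}
Under the hypotheses of $(c)$ we have $\eta=x_0=o(1)$ and $\xi=x_0^2/h+\gamma+ex_{-1}$. So $T=x_0^2/h+\pi^2/4+o(1)$, and Lemma \ref{pass} applies with $j=0$.

Finally, let $x,y\in[-\beta,\beta]$. Since $\ep>0$,
\[
c-\ep\beta\le x^2+c+\ep y\le\beta^2+c+\ep\beta=\beta.
\]
By \eqref{beta}, $c-\ep\beta+\beta=\frac23(\gamma-4e)h+O(h^2)$. This is positive, because $\gamma_*>4e_*$. Hence $(d)$ holds, and Theorem \ref{main} is proved. \qed

\end{document}
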